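\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{natbib}
\usepackage{enumitem}
\usepackage[ruled,linesnumbered,noend]{algorithm2e}
\usepackage{parskip}
\usepackage[hidelinks]{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\hR}{\hat{\mathcal{R}}}
\newcommand{\swap}{\mathrm{swap}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\indep}{\perp\!\!\!\perp}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\title{\bf Discovering non-additive interactions with finite-sample control of the false discovery rate}
\author{Claude}
\date{Autonomous unpublished manuscript}

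\begin{document}
\maketitle

\begin{abstract}
Existing model-X tests can establish that a variable matters, globally or within a subgroup, but not that its effect depends on another variable. We show that such interactions can also be discovered with finite-sample control of the false discovery rate, without any smoothness, sparsity or moment condition on the outcome. The guarantee covers interactions of every order, arbitrarily dependent variables, subgroups picked after seeing the data, and any machine learning model. We prove that no test that is valid conditional on the outcomes, as the knockoff filter is, can solve this problem. Our method instead uses knockoffs to place each individual at a random corner of a box, and bets on an asymmetrically clipped contrast. If the variables have a positive density and the outcome has a mean, it detects every non-additive regression function. In sparse searches, it attains the sharp discovery boundary of the Gaussian parametric model, provided that the fitted model is consistent at a logarithmic rate.
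\end{abstract}

\section{Introduction}

\subsection{Motivation}

Once a study has found which variables are relevant to an outcome, the next question is how they combine. A geneticist wants to know whether a variant acts more strongly in women than in men, or whether two variants together do more than the sum of their separate effects. A trialist asks the same about two treatments. Flexible predictive models suggest such interactions in large numbers, and it is hard to tell which of them are real.

For the first question, the model-X framework of \citet{candes2018} gives an unusually strong answer. If the distribution of the explanatory variables $X$ is known, relevant variables can be selected with finite-sample control of the false discovery rate (FDR), however the outcome $Y$ depends on $X$. \citet{gablenz2024} moved this guarantee towards the second question. Their local knockoff filter finds subgroups, defined by covariates $Z$, in which a variable is associated with the outcome.

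A local association is not yet an interaction, as those authors point out. Rejecting a hypothesis in women and failing to reject it in men does not show that the sexes differ. An effect that is twice as large in one sex cannot be expressed by their hypotheses at all. They also leave open the study of interactions between explanatory variables.

The obstacle is that, in the absence of an interaction, each variable may still have an arbitrary effect on each individual. We then cannot say what the outcome would have been at another value of $X$, so there is no randomization distribution to compute. Averaging does not help either, since hypotheses about a mean are untestable without a tail condition \citep{bahadur1956}. This paper shows that exact inference is nevertheless possible, and that in sparse searches it costs no power asymptotically.

\subsection{Main Contributions and Outline}

Section~\ref{sec:methods} defines the hypothesis that a set of variables does not interact within a subgroup, and introduces the \emph{Knockoff Interaction Filter} (KIF). Theorem~\ref{thm:fdr} states that the KIF controls the FDR in finite samples under the model-X assumption alone. Sets of size one give the local hypotheses of \citet{gablenz2024}, with subgroups that may now involve the other explanatory variables.

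Section~\ref{sec:power} studies power. The KIF is consistent against all non-additive regression functions, and it turns the accuracy of any predictive model into evidence at an explicit rate (Theorem~\ref{thm:detect}). When $s$ interactions are sought among $m\gg s$ candidates, it finds one of standardized size
\[
\sqrt{2\log(m/s)}+b
\]
with asymptotic probability at least $\Phi(b)$, where $\Phi$ is the standard normal distribution function (Theorem~\ref{thm:upper}). No procedure with vanishing FDR can do better, even in a Gaussian model where only the locations of the interactions are unknown (Theorem~\ref{thm:lower}). Theorem~\ref{thm:limits} shows that conditioning on the outcomes must fail, that our hypotheses cannot be weakened to statements about means, and that the constant in our construction is exact.

Section~\ref{sec:environment} treats interactions with an environment, such as sex, whose distribution is unknown. Implementation details and proofs are in the appendices. The paper is theoretical and reports no experiments.

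\subsection{Related Work}

Our notion of interaction is that of \citet{friedman2008} and \citet{sorokina2008}, extended to allow random effects. \citet{chen2024} search for these interactions with knockoffs and report FDR control in experiments. \citet{gao2026} obtain asymptotic FDR control for a different target, namely interactions that replicate across fitted models. Classical tests of additivity and of effect modification are asymptotic \citep{sperlich2002,crump2008}. We know of no earlier procedure with a finite-sample FDR guarantee for interactions in an unrestricted outcome model.

In causal inference, studentized randomization tests of factorial contrasts are exact under a sharp null and asymptotically valid otherwise \citep{wu2021}. Exact tests exist for nulls that are sharp up to a finite-dimensional parameter \citep{ding2016}, for bounded nulls \citep{caughey2023}, and for compatibility of two samples \citep{bugni2026}. Like the last of these, our hypotheses assert the existence of a coupling, but for an interaction it involves at least four distributions.

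We build on several existing ideas. Our clipping function is, up to an affine map, the piecewise linear dual function with which \citet{embrechts2006} bound sums of dependent risks; see also \citet{puccetti2019}. \citet{ji2023} use dual functions to bound partially identified causal effects. Betting has been used for bounded means \citep{waudby2024} and for model-X tests of conditional independence \citep{shaer2023,grunwald2024}. Our selection step is the e-BH rule of \citet{wang2022}, which \citet{gablenz2025} combined with knockoffs to choose among resolutions. The form of our discovery boundary, and the block prior in its lower bound, follow the work of \citet{abraham2024} on sequence models.

\section{Methods}\label{sec:methods}

\subsection{Review of Local Conditional Hypotheses}

We work in the setting of \citet{gablenz2024}. Individual $i\in[n]=\{1,\dots,n\}$ has explanatory variables $X^i\in\R^p$, covariates $Z^i$ and an outcome $Y^i\in\R$. The covariates are held fixed and the individuals are independent. We write $P_i$ for the law of $X^i$, and $p^i(\cdot\mid x)$ for the law of $Y^i$ given $X^i=x$. The latter may change arbitrarily with $i$.

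A local conditional hypothesis states that $Y^i\indep X^i_j\mid X^i_{-j}$ for all individuals whose covariates lie in a given set. Equivalently, for these individuals $p^i(\cdot\mid x)$ is the law of $F_i(x_{-j},U)$ for some function $F_i$, where $U$ is uniform on $[0,1]$. This second form extends naturally to several variables.

\subsection{Interaction Hypotheses}

Let $A\subseteq[p]$ have $d\ge1$ elements. A function $f$ on $\R^p$ is \emph{$A$-additive} if
\begin{equation}\label{eq:additive}
f(x)=\sum_{j\in A}f_j(x_{-j})
\end{equation}
for some functions $f_j$. For $A=\{j,k\}$, this says that the effect of changing $x_j$ does not depend on $x_k$. Both variables may still have nonlinear effects and interact with all the others. All sets and functions in this paper are assumed measurable.

A \emph{subgroup} for $A$ is a set $G$ of values of $(x_{-A},z)$, and $\one_G$ denotes its indicator. The \emph{interaction hypothesis} for $h=(A,G)$ is
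\begin{equation}\label{eq:null}
\cH_h:\quad
\parbox{0.76\textwidth}{for each $i\in[n]$ there is a function $F_i(x,u)$, $A$-additive in $x$ for every $u$, such that $p^i(\cdot\mid x)$ is the law of $F_i(x,U)$ for $P_i$-almost all $x$ with $(x_{-A},Z^i)\in G$.}
\end{equation}
The uniform variable $U$ stands for everything unobserved about an individual.

For example, $\cH_h$ holds if $Y=\mu(X)+\varepsilon$, where $\mu$ is $A$-additive and $\varepsilon$ is independent of $X$. For $A=\{1,2\}$ it also holds if $Y=\beta_0+\beta_1X_1+\beta_2X_2$, where the random coefficients are independent of $X$ and have any joint law, however heavy-tailed. In a randomized experiment, it holds whenever the potential outcomes of every unit are $A$-additive. A correct rejection then means that the treatments interact for some units in $G$.

\subsection{Modeling Assumptions and Knockoffs}

Our only assumption is that the laws $P_i$ are known, so that knockoffs can be generated. These are needed for one set $A$ at a time. Let $x$ and $\tilde x$ agree outside $A$. For $S\subseteq A$, let $\swap_S(x,\tilde x)$ be the pair obtained by exchanging $x_j$ and $\tilde x_j$ for all $j\in S$, and let $x^S$ be its first component. The $2^d$ points $x^S$ are the corners of a box.

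We call $\tilde X$ a \emph{knockoff for $A$} if it agrees with $X$ outside $A$, is generated from $X$ without looking at $Y$, and satisfies
\begin{equation}\label{eq:swap}
\swap_S(X,\tilde X)\overset{d}{=}(X,\tilde X),\qquad S\subseteq A .
\end{equation}
Given the box, the individual is therefore equally likely to be at any corner. Ordinary model-X knockoffs provide such a vector after their coordinates outside $A$ are discarded. Appendix~\ref{app:implementation} gives a direct construction that needs only $2^d$ evaluations of an unnormalized density.

For a function $g$ on $\R^p$, define
\begin{equation}\label{eq:delta}
\Delta g(x,\tilde x)=2^{-d}\sum_{S\subseteq A}(-1)^{|S|}g(x^S).
\end{equation}
This vanishes if $g$ is $A$-additive. A function $w(x,\tilde x)$ is \emph{alternating} if $w\circ\swap_S=(-1)^{|S|}w$ for all $S\subseteq A$. A \emph{contrast} for $(A,G)$ is an alternating function that vanishes outside $G$. Examples are $\one_G\Delta g$ and $\one_G\prod_{j\in A}(x_j-\tilde x_j)$.

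\subsection{A Test for a Fixed Interaction Hypothesis}

Take a contrast $w$ and any predictive model $\hat\mu:\R^p\to\R$, and define
\begin{equation}\label{eq:T}
T(x,\tilde x,y)=w(x,\tilde x)\,\bigl\{y-\hat\mu(x)+\Delta\hat\mu(x,\tilde x)\bigr\}.
\end{equation}
The term in braces subtracts from $y$ everything the model predicts, except for the interaction under test. For any function $f$,
\begin{equation}\label{eq:zerosum}
\sum_{S\subseteq A}T\bigl(\swap_S(x,\tilde x),f(x^S)\bigr)
=2^dw\,(\Delta f-\Delta\hat\mu+\Delta\hat\mu)=2^dw\,\Delta f .
\end{equation}
Under $\cH_h$, the observed $T$ is thus a uniform draw from $2^d$ unknown numbers that add up to zero.

This property is much stronger than having mean zero. A mean is untestable because an extremely rare, extremely large value can offset all the others. Here the offsetting value must have probability at least $2^{-d}$. To use this fact, fix $\kappa\ge2^d$, with $\kappa=2^d$ by default, and define for $a\in(0,1]$
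\begin{equation}\label{eq:clip}
\phi_a(v)=\max\Bigl\{-a,\ \min\Bigl\{v,\ \frac{a}{\kappa-1}\Bigr\}\Bigr\}.
\end{equation}

\begin{lemma}\label{lem:clip}
If $N\le\kappa$ and $v_1+\dots+v_N=0$, then $\phi_a(v_1)+\dots+\phi_a(v_N)\le0$.
\end{lemma}

Consequently $1+\phi_a(T)$ is nonnegative and has mean at most one under $\cH_h$. Because $\phi_a$ is the identity near zero, clipping hardly affects the small bets that are appropriate for weak interactions.

We multiply these factors over the individuals, taken in a fixed order. A \emph{strategy} consists of a number $a$ and of rules that choose a contrast $w_i$ and a model $\hat\mu_i$ from the first $i-1$ individuals. Draw $B\ge1$ knockoffs $\tilde X^{i,1},\dots,\tilde X^{i,B}$ independently given $X^i$. Let $T_{i,\ell}$ be the value of \eqref{eq:T} at $(X^i,\tilde X^{i,\ell},Y^i)$, computed with $w_i$ and $\hat\mu_i$. The \emph{wealth} of the strategy is
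\begin{equation}\label{eq:wealth}
W=\prod_{i=1}^ne_i,\qquad e_i=1+\frac1B\sum_{\ell=1}^B\phi_a(T_{i,\ell}).
\end{equation}
Every individual is used first for testing and then for training, so the sample is not split. Finally, the evidence against $\cH_h$ is a mixture $E_h=\sum_k\nu_kW^{(k)}$ over countably many strategies, with fixed weights $\nu_k>0$ whose sum is at most one.

\subsection{A Filter for Data-Driven Interaction Hypotheses}

Let $\cC$ be a finite family of candidates $h=(A,G)$, with weights $\pi_h>0$ that sum to one. The sets $A$ may overlap and have different sizes, and the subgroups may overlap too. Following \citet{wang2022}, we call $\mathcal R\subseteq\cC$ \emph{self-consistent} at level $\alpha$ if
\begin{equation}\label{eq:sc}
\pi_hE_h\ge\frac1{\alpha|\mathcal R|}\qquad\text{for all }h\in\mathcal R .
\end{equation}
A union of self-consistent sets is self-consistent, so there is a largest one, which is found by sorting. The analyst may instead report any other such set, chosen after seeing all the data. One might, for instance, require disjoint subgroups for each $A$.

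\begin{algorithm}[htb]
\caption{Knockoff Interaction Filter (KIF)}\label{alg:kif}
\KwIn{Data; laws $P_i$; candidates $\cC$ with weights $\pi$; strategies with weights $\nu$; FDR level $\alpha\in(0,1)$.}
\For{$i=1,\dots,n$}{
 Update the models and contrasts using individuals $1,\dots,i-1$\;
 \For{$h=(A,G)\in\cC$}{
  Draw $B$ knockoffs of $X^i$ for $A$\;
  Multiply the wealth of each strategy by its factor $e_i$ in \eqref{eq:wealth}\;
 }
}
Compute $E_h=\sum_k\nu_kW^{(k)}$ for all $h\in\cC$\;
\KwOut{A self-consistent set $\hR$, by default the largest one.}
\end{algorithm}

\begin{theorem}\label{thm:fdr}
Let $\cC_0=\{h\in\cC:\cH_h\text{ is true}\}$. For all $n$ and $p$, all laws $P_i$ and $p^i$, and all strategies, Algorithm~\ref{alg:kif} satisfies $\E[E_h]\le1$ for every $h\in\cC_0$, and
\[
\mathrm{FDR}=\E\left[\frac{|\hR\cap\cC_0|}{\max(1,|\hR|)}\right]\le\alpha .
\]
\end{theorem}

The hypothesis \eqref{eq:null} concerns the whole conditional distribution, so it can fail because of strong heteroscedasticity alone. In two common situations, the discoveries can be read as statements about the regression function.

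\begin{proposition}\label{prop:weaker}
Theorem~\ref{thm:fdr} remains true if $\cC_0$ is enlarged in either of the following ways.
\begin{enumerate}[label=(\alph*)]
\item If $\kappa\ge2^{d+1}$, one may add every $h$ that satisfies \eqref{eq:null} with $F_i(x,U)$ replaced by $F_i(x,U)+\omega F'_i(x,U)$, where $F_i'$ is arbitrary and $\omega$ is an independent uniform sign. This covers an $A$-additive function plus symmetric noise whose law depends arbitrarily on $x$.
\item If $Y^i$ and $\hat\mu_i$ take values in $[0,1]$ and $|w_i|\le2a/3$, one may add every $h$ for which all the functions $\E[Y^i\mid X^i=x]$ are $A$-additive on $G$. This covers binary outcomes with additive risks.
\end{enumerate}
\end{proposition}

Here and below, a function is \emph{$A$-additive on $G$} if it agrees almost surely on $G$ with an $A$-additive function.

\section{Power}\label{sec:power}

In Sections~\ref{sec:shape} and~\ref{sec:boundary} the individuals are i.i.d. We absorb $Z$ into $X$, as coordinates that never belong to $A$, and we write $P$ for the law of $X$ and $\mu(x)=\E[Y\mid X=x]$. The set $\hR$ is the largest self-consistent set. The conditions below are needed only for power.

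\subsection{Power: Finding Interactions of Unknown Shape}\label{sec:shape}

Fix $h=(A,G)$ and $B$. We measure the interaction in a function $g$ by $\|g\|_h^2=\E[\one_G\,\Delta g(X,\tilde X)^2]$, where the expectation is over a fresh pair $(X,\tilde X)$.

\begin{theorem}\label{thm:detect}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item Let $P$ have a positive density with respect to a product of probability measures, and use the knockoffs of Appendix~\ref{app:general}. There is a single mixture of strategies with the following property. Whenever $\E|Y|<\infty$ and $\mu$ is not $A$-additive on $G$,
\[
\liminf_{n\to\infty}\,n^{-1}\log E_h>0\qquad\text{almost surely}.
\]
In particular, for fixed $\pi_h$ and $\alpha$, we have $h\in\hR$ for all large $n$.
\item Let $P$ and the knockoffs be arbitrary. Suppose $\Var(Y\mid X)\le\sigma^2$, $|\mu|\le L$ and $|\hat\mu_i|\le L$, and put $V=\sigma^2+9L^2$. For every $n$ and $\beta\in(0,1)$, with probability at least $1-\beta$ the strategy with $a=1/2$ and $w_i=\one_G\Delta\hat\mu_i/(4\kappa V)$ has
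\[
\log W\ge\frac1{8\kappa V}\sum_{i=1}^n\bigl(\|\mu\|_h^2-\|\hat\mu_i-\mu\|_h^2\bigr)-\log\frac1\beta .
\]
\end{enumerate}
\end{theorem}

By part (b), evidence accumulates as soon as the model predicts the interaction better than the zero function does. The model does not need to learn the main effects.

\subsection{Power: Searching Among Many Candidates}\label{sec:boundary}

Now let $|\cC|=m$ and $\pi_h=1/m$, and attach a fixed contrast $w_h$ to each candidate. We use one strategy for each integer $u$:
\begin{equation}\label{eq:default}
a=\frac12,\qquad w_i=\frac{u}{\sqrt n}\,w_h,\qquad \nu_u\propto\frac1{1+u^2}.
\end{equation}
All of them share the same models $\hat\mu_i$. This choice requires no knowledge of the noise level, or of the number, signs or sizes of the interactions.

The relevant signal strength is defined through
\[
\psi_h(X)=\E[w_h\mid X],\qquad
\xi_h=\psi_h(X)\{Y-\mu(X)\}+\E[w_h\Delta\mu\mid X].
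\]
Let $\theta_h=\E[\xi_h]=\E[\psi_h(X)Y]$ and $\sigma_h^2=\Var(\xi_h)$, and put $z_h=\sqrt n\,|\theta_h|/\sigma_h$. If $\E[\psi_h^2]=1$, then $\theta_h$ is the coefficient of $\mu$ along $\psi_h$. If moreover the noise is homoscedastic and the interaction is weak, then $\sigma_h^2$ is close to the noise variance.

We consider sequences of problems in which everything may depend on $n$. Let $\|\cdot\|_q$ denote the $L^q$ norm over all sources of randomness, and let
\[
\mathrm{MSE}_n=\frac1n\sum_{i=1}^n\E\bigl[\{\hat\mu_i(X^i)-\mu(X^i)\}^2\bigr].
\]

\begin{theorem}\label{thm:upper}
Let $\cS\subseteq\cC$ be any set of $s\ge1$ candidates, and suppose $t=\sqrt{2\log(m/s)}\to\infty$. Assume that, for a constant $K$ and all $i\in[n]$ and $h\in\cS$,
\begin{enumerate}[label=(\roman*)]
\item $\kappa$, $\|Y\|_6$, $\|\hat\mu_i(X^i)\|_6$, $\|w_h\|_6$ and $1/\sigma_h$ are at most $K$;
\item $t^4(\mathrm{MSE}_n+1/n)\to0$, $\ t^2/B\to0$, and $\log(1/\alpha)=o(t)$.
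\end{enumerate}
Then the KIF with the strategies \eqref{eq:default} satisfies
\[
\frac{\E|\hR\cap\cS|}{s}\ \ge\ \frac1s\sum_{h\in\cS}\Phi(z_h-t)-o(1).
\]
\end{theorem}

It suffices that the mean squared error of the model be $o(1/\log^2m)$, which is far weaker than the usual requirement of $o(n^{-1/2})$ in semiparametric inference. The number of candidates may be as large as $\exp\{o(\sqrt n)\}$, and $\alpha$ may tend to zero. The next result shows that the bound cannot be improved.

\begin{theorem}\label{thm:lower}
Fix $b\in\R$ and constants $K$ and $D$. Suppose that, for each $h\in\cC$, we have $\E[\psi_h^2]=1$ and $\|w_h\|_6\le K$, and there are at most $D$ candidates $(A,G)\in\cC$ for which $\psi_h$ is not $A$-additive on $G$. Let $t=\sqrt{2\log(m/s)}\to\infty$ with $t^4/n\to0$, and consider the models
\begin{equation}\label{eq:lowermodel}
Y=\frac{t+b}{\sqrt n}\sum_{h\in\cS}\psi_h(X)+\varepsilon,\qquad\varepsilon\sim\mathcal N(0,1),\quad\varepsilon\indep X,\quad|\cS|=s .
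\end{equation}
For any sequence of selection procedures $\hR$, there are sets $\cS$ for which $z_h=t+b+o(1)$ uniformly over $h\in\cS$, and
\[
\frac{\E|\hR\cap\cS|}{s}\ \le\ \Phi(b)+\mathrm{FDR}+o(1).
\]
\end{theorem}

As an example, let $X\sim\mathcal N(0,\Theta^{-1})$ for any positive definite $\Theta$, and search all $m=\binom p2$ pairs in the whole population. The contrasts of Appendix~\ref{app:gaussian} satisfy $\E[\psi_{jk}^2]=1$ and $\|w_{jk}\|_6\le5$, and for smooth $\mu$ they give
\begin{equation}\label{eq:gaussz}
z_{jk}=\frac{\sqrt n\,\bigl|\E[\partial_j\partial_k\mu(X)]\bigr|}{\sigma_{jk}\sqrt{\Theta_{jj}\Theta_{kk}+\Theta_{jk}^2}} .
\end{equation}
Theorem~\ref{thm:upper} places no restriction on $\Theta$. Theorem~\ref{thm:lower} applies when the rows of $\Theta$ have boundedly many nonzero entries. If also $st^6/n\to0$, the models constructed in its proof satisfy the conditions of Theorem~\ref{thm:upper} with $\hat\mu_i=0$. Indeed, they have $\|\mu\|_2^2=s(t+b)^2/n$, and $\|\mu\|_6\le5\|\mu\|_2$ by Gaussian hypercontractivity. Letting $\alpha\to0$ slowly, the two bounds meet at $\Phi(b)$.

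Gaussian variables are not special. Under an overlap condition, Appendix~\ref{app:general} shows that every direction in $L^6$ orthogonal to the additive functions arises as some $\psi_h$. Restricting attention to boxes therefore loses no signal.

\subsection{Limits of Interaction Testing}

The simplest design already shows which features of our approach are necessary.

\begin{theorem}\label{thm:limits}
Let $X^i$ be uniform on $\{-1,1\}^d$ with $d\ge2$. Let $A=[d]$, let $G$ be the whole population, and write $M=2^d$ and $\chi(x)=\prod_jx_j$.
\begin{enumerate}[label=(\alph*)]
\item A test of $\cH_h$ that has level $\alpha$ conditional on $(Y^1,\dots,Y^n)$ rejects with probability at most $\alpha$ on every data set.
\item A test that has level $\alpha$ whenever $\E[Y\mid X]$ is $A$-additive has power at most $\alpha$ against every i.i.d.\ model with $\E|Y|<\infty$.
\item Every level-$\alpha$ test of $\cH_h$ has power at most $\alpha\{M/(M-1)\}^n$ against every alternative. When $Y=\chi(X)$, one of our strategies has wealth exactly $\{M/(M-1)\}^n$.
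\item Let $Y=\theta\chi(X)+\varepsilon$, with $\varepsilon$ standard Cauchy and independent of $X$. If $|\theta|\le\log(M-1)/\pi$, then $\cH_h$ is true. There is a single mixture of our strategies for which $E_h$ grows exponentially, almost surely, whenever $|\theta|>\log(M-1)/\pi$.
\end{enumerate}
\end{theorem}

The guarantees of the model-X knockoff filter, of its local version and of the conditional randomization test all hold conditional on the outcomes. By part (a), no choice of statistic can extend such a guarantee to interactions and retain power. Part (b) is the argument of \citet{bahadur1956} in our setting. Parts (c) and (d) show that the ratio $2^d-1$ between the two clipping levels is exact, both for strong signals and for heavy tails. Part (d) also shows that some tail condition is needed for consistency.

\section{Interactions with an Environment}\label{sec:environment}

We return to the question of whether a genetic variant acts differently in women and men. Suppose the triples $(X^i,Y^i,Z^i)$ are i.i.d. As in \citet{gablenz2024}, the law of $X$ given $Z$ is known, but the law of $Z$ is not. We regard $Z$ as one additional variable, with index $p+1$. For $A=\{j,p+1\}$, hypothesis \eqref{eq:null} says that $Y$ can be generated as
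\[
F'(X_{-j},Z,U)+F''(X,U).
\]
Thus the environment may shift the outcome and modify the effects of other variables. The effect of $X_j$ may vary between individuals, but the environment does not modify it.

Place the observed values $Z^1,\dots,Z^n$ in an urn. Let $P_i$ be the law of $(X,Z)$ under which $Z$ is drawn uniformly from what remains after $Z^1,\dots,Z^{i-1}$ are removed, and $X$ is drawn from its known conditional law.

\begin{corollary}\label{cor:urn}
With knockoffs generated for these laws $P_i$, Theorem~\ref{thm:fdr} and Proposition~\ref{prop:weaker} hold for candidates with arbitrary sets $A\subseteq[p+1]$.
\end{corollary}

If sex is independent of the autosomal genotypes, the knockoffs are simple. One resamples $X_j$ given $X_{-j}$ and, independently, draws a second label from the same urn. The result is a list of variants whose effects are modified by sex, with finite-sample FDR control for that claim.

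\section{Discussion}

Knowledge of the distribution of the explanatory variables suffices for exact inference on how they combine. The key fact is that, under additivity, the values of a contrast at the equally likely corners of a knockoff box add up to zero. Our validity argument is unchanged if each $X_j$ is a block of variables, such as a group of variants in linkage disequilibrium.

Several limitations remain. Additivity depends on the scale of the outcome, which the analyst must choose. We have not quantified the effect of errors in the laws $P_i$. The sharp boundary is asymptotic, concerns prespecified directions $\psi_h$, and requires $m/s\to\infty$. When interactions are abundant, the e-BH rule is conservative. The lower bound does not cover Gaussian designs with dense precision matrices. Finally, the evidence depends on the order of the individuals, although averaging $E_h$ over random orders preserves Theorem~\ref{thm:fdr}. An empirical study of the method at biobank scale is a natural next step.

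\appendix
\renewcommand{\thesection}{A\arabic{section}}
\renewcommand{\theequation}{A\arabic{equation}}
\renewcommand{\theproposition}{A\arabic{proposition}}
\renewcommand{\thelemma}{A\arabic{lemma}}
\setcounter{equation}{0}
\setcounter{proposition}{0}
\setcounter{lemma}{0}

\section{Method Implementation}\label{app:implementation}

\subsection{Knockoffs and Contrasts for General Variables}\label{app:general}

Let $P$ have density $\rho$ with respect to a product $Q=\bigotimes_jQ_j$ of probability measures, and put $\underline\rho(x,\tilde x)=\min_{S\subseteq A}\rho(x^S)$. Propose $\tilde X_A$ from $Q_A=\bigotimes_{j\in A}Q_j$, and accept it with probability $\underline\rho(X,\tilde X)/\rho(X)$. Otherwise set $\tilde X=X$. This is a Metropolis-type construction in the spirit of \citet{bates2021}, with a single acceptance step for the whole box.

\begin{proposition}\label{prop:general}
These knockoffs satisfy \eqref{eq:swap}. Suppose also that $0<\rho(x)\le\Lambda\rho(x')$ whenever $x$ and $x'$ agree outside $A$. Let $\psi\in L^6(P)$ vanish outside $G$ and satisfy $\E[\psi(X)\mid X_{-j}]=0$ for all $j\in A$. Then
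\[
w=2^d\,\Delta(\rho\psi)/\underline\rho
\]
is a contrast with $\E[w\mid X]=\psi(X)$ and $\|w\|_6\le2^d\Lambda\|\psi\|_6$.
\end{proposition}

The condition on $\psi$ says that it is orthogonal to all sums \eqref{eq:additive} with square-integrable terms. In particular, one may take the normalized residual of $\one_G\mu$ after projection on the closure of these sums, if it is nonzero and lies in $L^6$. Then $\theta_h$ is the $L^2$ distance from $\one_G\mu$ to that closure.

\subsection{Knockoffs and Contrasts for Gaussian Variables}\label{app:gaussian}

Let $X\sim\mathcal N(0,\Theta^{-1})$, $A=\{j,k\}$ and $J=\Theta_{jj}\Theta_{kk}+\Theta_{jk}^2$. Let $\Gamma$ be the $2\times2$ diagonal matrix with entries $1/(2\Theta_{jj})$ and $1/(2\Theta_{kk})$. Draw
\begin{equation}\label{eq:gaussko}
\delta\mid X\sim\mathcal N\bigl(\Gamma(\Theta X)_A,\ \Gamma-\Gamma\Theta_{AA}\Gamma\bigr),\qquad\tilde X_A=X_A-2\delta,
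\end{equation}
and use the contrast $w_{jk}=J^{-1/2}\,\Theta_{jj}\Theta_{kk}(x_j-\tilde x_j)(x_k-\tilde x_k)$.

\begin{proposition}\label{prop:gauss}
These knockoffs satisfy \eqref{eq:swap}. Moreover, $\|w_{jk}\|_6\le5$,
\[
\psi_{jk}(x)=J^{-1/2}\bigl\{(\Theta x)_j(\Theta x)_k-\Theta_{jk}\bigr\},
\]
and $\E[\psi_{jk}^2]=1$. If $\mu$ has continuous second derivatives of polynomial growth, then \eqref{eq:gaussz} holds.
\end{proposition}

The last statement is the second-order Stein identity, as used by \citet{li1992}.

\section{Mathematical Proofs}

Let $\cF_i$ be the $\sigma$-field generated by the data and all the knockoffs of the first $i$ individuals. Any independent randomness used in training is included in $\cF_0$.

\begin{lemma}\label{lem:delta}
Let $g$ be a function on $\R^p$ and let $(X,\tilde X)$ satisfy \eqref{eq:swap}.
\begin{enumerate}[label=(\roman*)]
\item The function $\Delta g$ is alternating. It is zero if $g$ is $A$-additive, and $\one_G\Delta g(X,\tilde X)=0$ almost surely if $g$ is $A$-additive on $G$.
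\item For fixed $\tilde x_A$, the function $x\mapsto g(x)-2^d\Delta g(x,\tilde x)$ is $A$-additive.
\item If $w$ is alternating and $wg(X)$ is integrable, then $\E[w\,g(X)]=\E[w\,\Delta g]$.
\item For $q\ge1$, we have $\|\Delta g(X,\tilde X)\|_q\le\|g(X)\|_q$.
\end{enumerate}
\end{lemma}

\begin{proof}
The corner of $\swap_R(x,\tilde x)$ indexed by $S$ is $x^{R\triangle S}$, so $\Delta g$ is alternating. If $g$ does not depend on $x_j$, where $j\in A$, the terms $S$ and $S\triangle\{j\}$ in \eqref{eq:delta} cancel. Each $X^S$ has the law of $X$, which completes (i) and gives (iv). The function in (ii) equals $-\sum_{S\ne\emptyset}(-1)^{|S|}g(x^S)$, and each term omits a coordinate in $A$. For (iii), \eqref{eq:swap} gives $\E[w\,g(X)]=(-1)^{|S|}\E[w\,g(X^S)]$, and we average over $S$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:clip}]
If all the numbers are at least $-a$, then $\phi_a(v_k)\le v_k$ for every $k$. Otherwise one clipped value equals $-a$, and the others add up to at most $(N-1)a/(\kappa-1)\le a$.
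\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fdr}]
Fix $h\in\cC_0$, a strategy, $i$ and $\ell$. Condition on $\cF_{i-1}$, which fixes $w_i$ and $\hat\mu_i$. Since $w_i$ vanishes outside $G$, hypothesis \eqref{eq:null} implies that $T_{i,\ell}$ has the law of $T(X,\tilde X,F_i(X,U))$, where $(X,\tilde X)$ satisfies \eqref{eq:swap} and is independent of $U$. The function $\phi_a$ is bounded, so we may average over the swaps:
\[
\E[\phi_a(T_{i,\ell})\mid\cF_{i-1}]
=2^{-d}\,\E\Bigl[\sum_{S\subseteq A}\phi_a\Bigl(T\bigl(\swap_S(X,\tilde X),F_i(X^S,U)\bigr)\Bigr)\Bigm|\cF_{i-1}\Bigr].
\]
Identity \eqref{eq:zerosum} holds because both $w_i$ and $\Delta\hat\mu_i$ are alternating. Applied to $f=F_i(\cdot,U)$, it shows that the $2^d$ arguments of $\phi_a$ add up to zero. By Lemma~\ref{lem:clip}, the right-hand side is nonpositive.

Thus $e_i\ge0$ and $\E[e_i\mid\cF_{i-1}]\le1$. It follows that $\E[W]\le1$ for each strategy, and hence $\E[E_h]\le1$. Finally, as in \citet{wang2022}, \eqref{eq:sc} gives
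\[
\frac{|\hR\cap\cC_0|}{\max(1,|\hR|)}\le\alpha\sum_{h\in\cC_0}\pi_hE_h,
\]
and the right-hand side has expectation at most $\alpha$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:weaker}]
It suffices to show that $\E[\phi_a(T_{i,\ell})\mid\cF_{i-1}]\le0$ for the added candidates. In case (a), average over the swaps and over the two values of $\omega$. The terms involving $F_i'$ cancel, so the $2^{d+1}$ resulting values of $T$ add up to zero and Lemma~\ref{lem:clip} applies.

In case (b), $|\Delta\hat\mu_i|\le1/2$, so $|T_{i,\ell}|\le a$ and $\phi_a(T_{i,\ell})\le T_{i,\ell}$. Let $\mu_i(x)=\E[Y^i\mid X^i=x]$. Lemma~\ref{lem:delta}(iii) and (i) give $\E[T_{i,\ell}\mid\cF_{i-1}]=\E[w_i\Delta\mu_i\mid\cF_{i-1}]=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:urn}]
Add the unordered contents of the urn to $\cF_0$. Given these contents, the order of the $Z^i$ is uniformly random. Given all the $Z^i$, the pairs $(X^i,Y^i)$ are independent with their original conditional laws. The knockoffs of earlier individuals depend only on the earlier data, the urn and external randomness. Hence, given $\cF_{i-1}$, the pair $(X^i,Z^i)$ has law $P_i$, and the conditional law of $Y^i$ is unchanged. A statement that holds for almost all $(x,z)$ in the population also holds, almost surely, for $P_i$-almost all $(x,z)$. The two preceding proofs use nothing else.
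\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:general}]
The law of $(X,\tilde X_A)$ is the sum of
\begin{equation}\label{eq:boxlaw}
\underline\rho(x,\tilde x)\,Q(dx)\,Q_A(d\tilde x_A)
\end{equation}
and a measure on $\{\tilde x=x\}$. Both are invariant under swaps, which gives \eqref{eq:swap}. Since $\underline\rho$ is invariant, $w$ is a contrast. It vanishes when $\tilde x=x$, so
\[
\E[w\mid X=x]=\frac1{\rho(x)}\sum_{S\subseteq A}(-1)^{|S|}\int(\rho\psi)(x^S)\,Q_A(d\tilde x_A).
\]
By assumption, $\int\rho\psi\,dQ_j=0$ almost everywhere for each $j\in A$. By Fubini's theorem, all terms with $S\ne\emptyset$ vanish, and the remaining term is $\psi(x)$. The norm bound follows from $|w|\le\Lambda\sum_S|\psi(x^S)|$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:gauss}]
Given $X_{-A}$, the vector $X_A$ is normal with covariance $\Theta_{AA}^{-1}$ and with a mean $c$ such that $\Theta_{AA}(X_A-c)=(\Theta X)_A$. Since $\Theta_{jk}^2<\Theta_{jj}\Theta_{kk}$, we have $\Gamma\prec\Theta_{AA}^{-1}$. Conditionally on $X_{-A}$, we may therefore write $X_A=\zeta+\delta$, with independent $\delta\sim\mathcal N(0,\Gamma)$ and $\zeta\sim\mathcal N(c,\Theta_{AA}^{-1}-\Gamma)$. The law of $\delta$ given $X$ is then the one in \eqref{eq:gaussko}, and $\tilde X_A=\zeta-\delta$. A swap changes the signs of some coordinates of $\delta$, which proves \eqref{eq:swap}.

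We have $w_{jk}=J^{-1/2}(2\Theta_{jj}\delta_j)(2\Theta_{kk}\delta_k)$. The two factors are independent centered normals with variances $2\Theta_{jj}$ and $2\Theta_{kk}$, so $\|w_{jk}\|_6\le2\cdot15^{1/3}<5$. The formula for $\psi_{jk}$ follows from \eqref{eq:gaussko}, and $\E[\psi_{jk}^2]=1$ because $\Theta X\sim\mathcal N(0,\Theta)$. If $\varphi$ is the Lebesgue density of $X$, then $J^{1/2}\psi_{jk}=\partial_j\partial_k\varphi/\varphi$. Two integrations by parts give $\theta_{jk}=J^{-1/2}\E[\partial_j\partial_k\mu(X)]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:detect}]
(a) For a rectangle $\Omega\subset\R^{2p}$ with rational corners, define the bounded contrast
\[
w_\Omega=\one_G\sum_{S\subseteq A}(-1)^{|S|}\,\one_\Omega\circ\swap_S .
\]
We mix over all strategies with $\hat\mu_i=0$ and $w_i=a\lambda w_\Omega$, where $a\in\{1/2,1/4,\dots\}$ and $\lambda\in\mathbb Q$. By \eqref{eq:swap}, $\E[w_\Omega Y]=2^d\,\E[\one_\Omega\one_G\Delta\mu]$.

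Suppose this were zero for every $\Omega$. The rectangles form a $\pi$-system that generates the Borel sets, so $\one_G\Delta\mu=0$ almost surely. Since $\underline\rho>0$ in \eqref{eq:boxlaw}, the same holds $Q\otimes Q_A$-almost everywhere. By Fubini's theorem, there is one $\tilde x_A$ for which $\Delta\mu(x,\tilde x)=0$ for almost all $x$ with $x_{-A}\in G$. By Lemma~\ref{lem:delta}(ii), $\mu$ would be $A$-additive on $G$.

Hence $\E[w_\Omega Y]\neq0$ for some $\Omega$. By dominated convergence, $\lambda^{-1}\E[\phi_1(\lambda w_\Omega Y)]\to\E[w_\Omega Y]$ as $\lambda\to0$. So $\gamma=\E[\phi_1(\lambda w_\Omega Y)]$ is positive for some rational $\lambda$. We have $\phi_a(av)=a\phi_1(v)$ and $|\phi_1|\le1$, and $\log(1+y)\ge y-y^2$ for $|y|\le1/2$. Therefore $\E[\log e_i]\ge a\gamma-a^2$, which is positive for small $a$. The strong law of large numbers, applied to this strategy, proves the exponential growth. Eventually $\{h\}$ is self-consistent, and then $h\in\hR$.

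(b) Let $y=\phi_{1/2}(v)$ and $c=1/\{2(\kappa-1)\}$. Then $|y|\le\min(|v|,1/2)$ and $v-y\le(v-c)_+\le v^2/(4c)$. Hence
\[
\frac1{1+y}=1-y+\frac{y^2}{1+y}\le1-v+\frac{\kappa-1}2v^2+2v^2\le1-v+2\kappa v^2 .
\]
Put $\lambda=1/(4\kappa V)$, and let $\langle\cdot,\cdot\rangle_h$ be the bilinear form associated with $\|\cdot\|_h$. By Lemma~\ref{lem:delta}(iii), $\E[T_{i,\ell}\mid\cF_{i-1}]=\lambda\langle\hat\mu_i,\mu\rangle_h$. Since $|\mu-\hat\mu_i+\Delta\hat\mu_i|\le3L$, we also have $\E[T_{i,\ell}^2\mid\cF_{i-1}]\le\lambda^2V\|\hat\mu_i\|_h^2$. By convexity of $y\mapsto1/(1+y)$,
\[
\E[1/e_i\mid\cF_{i-1}]\le1-\lambda\langle\hat\mu_i,\mu\rangle_h+\frac\lambda2\|\hat\mu_i\|_h^2=1-g_i\le e^{-g_i},
\]
where $g_i=(\lambda/2)(\|\mu\|_h^2-\|\hat\mu_i-\mu\|_h^2)$ is $\cF_{i-1}$-measurable. Thus $\E[\exp(\sum_ig_i)/W]\le1$, and Markov's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
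Fix $h\in\cS$ and drop it from the notation. Replacing $w$ by $-w$ if necessary, assume $\theta\ge0$. Constants $C$ depend only on $K$, and all estimates are uniform in $h$. We write $o_1(t)$ for a random variable whose $L^1$ norm is $o(t)$.

In this proof, $T_{i,\ell}$ denotes \eqref{eq:T} computed with the unscaled contrast $w$. Let $\bar T_i$ be its average over $\ell$, and let $\xi_i$ be the value of $\xi$ for individual $i$. By H\"older's inequality and Lemma~\ref{lem:delta}(iv), $\|T_{i,\ell}\|_3\le C$ and $\|\xi_i\|_3\le C$. In particular, $\sigma\le C$ and $z\le C\sqrt n$. We follow the strategy $u=\lceil t/\sigma\rceil$, and put $\lambda=u/\sqrt n$ and $v=u\sigma$. Then $u\le Ct$ and $t\le v\le t+C$.

\emph{Step 1: clipping is negligible.}
Let $x=\lambda\bar T_i$, $y=e_i-1$ and $\tau=B^{-1}\sum_\ell|\lambda T_{i,\ell}|^3$. For every real $r$, we have $|\phi_{1/2}(r)|\le|r|$ and $|\phi_{1/2}(r)-r|\le C\min(r^2,|r|^3)$. By the power mean inequality,
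\[
|x|,|y|\le\tau^{1/3},\qquad|y-x|\le C\min(\tau^{2/3},\tau),\qquad|y^2-x^2|\le C\tau .
\]
Since $|y|\le1/2$, we also have $|\log(1+y)-y+y^2/2|\le|y|^3$. Thus $|\log e_i-x+x^2/2|\le C\tau$. Summing over $i$ and using $n\lambda^3\le Ct^3/\sqrt n=o(t)$, we get
\begin{equation}\label{eq:step1}
\log W=\lambda\sum_i\bar T_i-\frac{\lambda^2}2\sum_i\bar T_i^2+o_1(t).
\end{equation}

\emph{Step 2: the errors of the model are negligible.}
Let $\eta_i=\bar T_i-\xi_i$. By Lemma~\ref{lem:delta}(iii), $\E[\bar T_i\mid\cF_{i-1}]=\theta$ for any $\hat\mu_i$, so the $\eta_i$ are martingale differences. With $g_i=\mu-\hat\mu_i$,
\[
\eta_i=\bigl(\bar T_i-\E[T_{i,1}\mid\cF_{i-1},X^i,Y^i]\bigr)+\E\bigl[w\,\{g_i(X^i)-\Delta g_i\}\bigm|\cF_{i-1},X^i\bigr].
\]
The first term has second moment at most $C/B$. The second has second moment at most
\[
C\|g_i(X^i)\|_3^2\le C\|g_i(X^i)\|_2\,\|g_i(X^i)\|_6\le C\|g_i(X^i)\|_2 .
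\]
Therefore $\bar\eta^2:=n^{-1}\sum_i\E[\eta_i^2]\le C(1/B+\mathrm{MSE}_n^{1/2})$, and $t\bar\eta\to0$ by (ii). It follows that
\[
\E\Bigl|\lambda\sum_i\eta_i\Bigr|\le u\bar\eta=o(t),\qquad
\lambda^2\sum_i\E|\bar T_i^2-\xi_i^2|\le Cu^2\bar\eta=o(t).
\]
Independent centered variables satisfy $\E|\sum_iV_i|^{3/2}\le2\sum_i\E|V_i|^{3/2}$ \citep{vonbahr1965}. Hence
\[
\lambda^2\,\E\Bigl|\sum_i(\xi_i^2-\sigma^2-\theta^2)\Bigr|\le Cu^2n^{-1/3}=o(t).
\]
With $N=\sum_i(\xi_i-\theta)/(\sigma\sqrt n)$, equation \eqref{eq:step1} becomes
\begin{equation}\label{eq:step2}
\log W=vN+\Bigl(vz-\frac{v^2z^2}{2n}\Bigr)-\frac{v^2}2+o_1(t).
\end{equation}

\emph{Step 3: the evidence against one hypothesis.}
Fix $b_0>0$. Suppose $z-t\ge-b_0$, and put $b=\min(z-t,b_0)$. The term in parentheses in \eqref{eq:step2} is increasing in $z$ up to $n/v$, which exceeds $C\sqrt n$ for large $n$. It is therefore at least its value at $t+b$, which is $v(t+b)-o(1)$. Since $vt-v^2/2=t^2/2-(v-t)^2/2$ and $\log(1/\nu_u)=O(\log t)$,
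\[
\log E_h\ge\frac{t^2}2+v(N+b)+o_1(t).
\]
On the other hand, $\log\{mt/(\alpha s)\}=t^2/2+o(t)$. The Berry--Esseen theorem now gives
\[
\PP\Bigl(E_h\ge\frac{mt}{\alpha s}\Bigr)\ge\Phi(b)-o(1)\ge\Phi(z-t)-\Phi(-b_0)-o(1).
\]
The final lower bound holds trivially when $z-t<-b_0$.

\emph{Step 4: the selection.}
Let $\cS'=\{h\in\cS:E_h\ge mt/(\alpha s)\}$. If $|\cS'|\ge s/t$, then $\cS'$ is self-consistent and hence contained in $\hR$. In all cases, therefore, $|\hR\cap\cS|\ge|\cS'|-s/t$. Take expectations, divide by $s$, and let first $n$ and then $b_0$ tend to infinity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Write $\theta=(t+b)/\sqrt n$. Join two distinct candidates by an edge if the function $\psi$ of one is not additive for the set and subgroup of the other. This graph has at most $Dm$ edges. By Tur\'an's theorem, it has an independent set of size at least $m/(2D+1)$. Within that set, choose $s$ disjoint blocks of size $k=\lfloor m/\{(2D+1)s\}\rfloor$, so that $\log k=t^2/2+O(1)$. Draw $\cS=\{h_1,\dots,h_s\}$ by picking $h_l$ uniformly from block $l$, independently over $l$.

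For each such $\cS$ and each $h\in\cS$, Lemma~\ref{lem:delta}(i) gives $w_h\Delta\mu=\theta w_h\Delta\psi_h$. By Lemma~\ref{lem:delta}(iii), the functions $\psi_h$ with $h\in\cS$ are orthonormal, and $\theta_h=\theta$. Moreover, $1\le\sigma_h^2\le1+K^4\theta^2$. Hence $z_h=(t+b)\{1+O(t^2/n)\}=t+b+o(1)$.

Fix $q>D$. At most $Ds$ hypotheses are false under \eqref{eq:lowermodel}. On the event $|\hR|>qs$, the false discovery proportion is thus at least $1-D/q$, and so
\begin{equation}\label{eq:long}
\PP(|\hR|>qs)\le\mathrm{FDR}+D/q .
\end{equation}
Let $R_l$ be the number of discoveries in block $l$. If $|\hR|\le qs$, at most $s/q$ blocks have $R_l>q^2$. Therefore
\begin{equation}\label{eq:split}
\frac{|\hR\cap\cS|}s\le\one\{|\hR|>qs\}+\frac1q+\frac1s\sum_{l=1}^s\one\{h_l\in\hR,\ R_l\le q^2\}.
\end{equation}

Fix $l$ and condition on the choices in the other blocks. Let $\PP_h$ be the law of the data when $h_l=h$. Let $\PP_0$ be the law when the term of block $l$ is removed from \eqref{eq:lowermodel}, and let $L_h=d\PP_h/d\PP_0$. Splitting according to whether $L_h>k/q^3$, and summing over $h$ in block $l$,
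\begin{align*}
\frac1k\sum_h\PP_h(h\in\hR,\ R_l\le q^2)
&\le\max_h\PP_h(L_h>k/q^3)+q^{-3}\,\E_0\bigl[R_l\one\{R_l\le q^2\}\bigr]\\
&\le\max_h\PP_h(L_h>k/q^3)+1/q .
\end{align*}
Under $\PP_h$,
\[
\log L_h=(t+b)\,\hat v^{1/2}N+\tfrac12(t+b)^2\,\hat v,\qquad\hat v=\frac1n\sum_i\psi_h(X^i)^2,
\]
where $N$ is standard normal. We have $\E[\hat v]=1$ and $\Var(\hat v)\le K^4/n$. Thus $\{\log L_h-\log(k/q^3)\}/t=N+b+o_{\PP}(1)$, and $\PP_h(L_h>k/q^3)\to\Phi(b)$ uniformly in $h$ and in the other blocks.

Combining this with \eqref{eq:long} and \eqref{eq:split}, the average over $\cS$ of $\E|\hR\cap\cS|/s-\mathrm{FDR}$ is at most $\Phi(b)+(D+2)/q+o(1)$. Since $q$ is arbitrary, this average is at most $\Phi(b)+o(1)$, and some $\cS$ does not exceed the average.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limits}]
A test is a function of the data with values in $[0,1]$, after averaging over any knockoffs or other external randomness. We use the following fact twice: a function $f$ on $\{-1,1\}^d$ with $\sum_x\chi(x)f(x)=0$ is $A$-additive. Indeed, $\Delta f(x,\tilde x)$ is zero if the two points share a coordinate, and equals $\pm M^{-1}\sum_x\chi(x)f(x)$ otherwise, so Lemma~\ref{lem:delta}(ii) applies.

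(a) Fix a data set $(x^i,y^i)_{i\in[n]}$ and consider the model $Y^i=y^i+\sum_j2^j(X^i_j-x^i_j)$. It satisfies $\cH_h$ because $d\ge2$. In this model, the event that $Y^i=y^i$ for all $i$ has positive probability and forces $X^i=x^i$ for all $i$. The conditional rejection probability on this event is the value of the test at the given data set.

(b) Independently for each individual, replace $Y$ by $-(1-\eta)\E[Y\mid X]/\eta$ with probability $\eta$. The new outcome has conditional mean zero, and the law of the data changes by at most $n\eta$ in total variation. Let $\eta\to0$.

(c) Let $p^i$ be the laws under the alternative. For individual $i$, draw $F_i(x)\sim p^i(\cdot\mid x)$ independently over $x$. Then overwrite the value at one uniformly chosen point so that $\sum_x\chi(x)F_i(x)=0$. This random table is a function of one uniform variable, and it defines a model that satisfies $\cH_h$. Its conditional laws are at least $(1-1/M)\,p^i(\cdot\mid x)$ as measures. Hence the level of any test is at least $(1-1/M)^n$ times its power.

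For the second claim, take $\tilde X=-X$, $B=1$, $\kappa=M$, $a=1$, $\hat\mu_i=0$ and $w=\prod_j\{(x_j-\tilde x_j)/2\}$, so that $w(X,\tilde X)=\chi(X)$. If $Y=\chi(X)$, then $T=1$ and $e_i=1+1/(M-1)$.

(d) \citet{puccetti2019} prove that there exist $M$ standard Cauchy variables with constant sum $c$ if and only if $|c|\le M\log(M-1)/\pi$. If $|\theta|\le\log(M-1)/\pi$, take such variables $C_x$, indexed by $x\in\{-1,1\}^d$, with sum $-M\theta$. Set $F(x)=\chi(x)(\theta+C_x)$. Then $\sum_x\chi(x)F(x)=0$, and $F(x)$ has the law of $\theta\chi(x)+\varepsilon$ by symmetry of the Cauchy distribution. So $\cH_h$ is true.

For the other case, use the construction in (c) with contrasts $a\lambda w$, mixing over $a\in\{1/2,1/4,\dots\}$ and $\lambda\in\mathbb Q$. By symmetry we may assume $\theta>\log(M-1)/\pi$. The variable $\chi(X)Y$ has the law of $\theta+\varepsilon$. Let $\bar F(y)=\PP(\varepsilon>y)$, which is asymptotic to $1/(\pi y)$. For small $\lambda>0$, put $r=1/\lambda$. Then
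\begin{align*}
\frac1\lambda\,\E\bigl[\phi_1\{\lambda(\theta+\varepsilon)\}\bigr]
&=\int_0^{r/(M-1)}\bar F(y-\theta)\,dy-\int_0^r\bar F(y+\theta)\,dy\\
&=\theta-\int_{r/(M-1)-\theta}^{r+\theta}\bar F(y)\,dy ,
\end{align*}
which tends to $\theta-\log(M-1)/\pi>0$ as $\lambda\to0$. The expectation is therefore positive for some rational $\lambda$, and we conclude as in the proof of Theorem~\ref{thm:detect}(a).
\end{proof}

\end{document}
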